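\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{theo}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newenvironment{proof}[1][Proof]{\medskip\noindent{\sc #1 : }\ignorespaces}
{\unskip\hfill$\square$\medskip}

\def\Z{{\bf Z}}
\def\Q{{\bf Q}}
\def\cS{{\cal S}}
\def\cC{{\cal C}}
\def\cU{{\cal U}}
\def\cO{{\cal O}}
\def\gp{\mathfrak{p}}
\def\gq{\mathfrak{q}}

\begin{document}

\centerline{\Large Mirimanoff polynomials in short intervals}
\vskip2mm
\centerline{\Large and the first case of Fermat's equation}
\vskip2mm
\centerline{\Large over totally real fields}
\vskip10mm
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\bf Abstract :} Let $t\neq0,\pm1$ lie in a field of characteristic
$p$. Among any $20\sqrt N$ consecutive indices $k\leq N<p$, more than
$N^{1/18}/4$ are odd and satisfy $M_k(t)\neq0$, where $M_k$ is the Mirimanoff
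polynomial. This sharpens an inequality of Karoubi and Lambre: a solution of the
first case of Fermat's equation over a totally real field $F$ forces many
non-trivial eigenspaces of the class group of $F(\zeta_p)$ in every such
interval. We deduce that, for every totally real $F$, the first case holds over
$F$ for all but $O_F(X^{17/18})$ primes $p\leq X$.
\bigskip

\noindent{\bf R\'esum\'e :} Nous minorons le nombre de polyn\^omes de Mirimanoff
non nuls en un point donn\'e et d'indice impair situ\'e dans un intervalle
court. Il en r\'esulte que, sur tout corps totalement r\'eel, le premier cas de
l'\'equation de Fermat est sans solution pour presque tout exposant premier.
\bigskip

\noindent{\bf Keywords :} Mirimanoff polynomials, Dennis trace, class group,
Fermat's equation, totally real field, Wronskian.
\bigskip

\noindent{\bf AMS classification :} Primary 11D41, 11R29. Secondary 11B68,
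11R18, 11R42.
\bigskip

\noindent 1. Mirimanoff polynomials as moments.

\noindent 1.1. The moments $u_e$.

\noindent 1.2. The space $W$.
\medskip

\noindent 2. Non-vanishing in short intervals.

\noindent 2.1. A determinant with one index.

\noindent 2.2. Functions of two indices.

\noindent 2.3. A determinant with two indices.
\medskip

\noindent 3. Applications to Fermat's equation.

\noindent 3.1. An element of $K_1(A;\Z/p)$ and its trace.

\noindent 3.2. Values of the Dedekind zeta function.

\noindent 3.3. The first case for almost all exponents.
\bigskip

Throughout, $p\geq5$ is a prime, $\zeta$ is a primitive $p$-th root of unity,
and $\Phi_p(X)=1+X+\cdots+X^{p-1}$. The letter $\kappa$ denotes a field of
characteristic $p$, and $t$ an element of $\kappa\setminus\{0,1,-1\}$. Intervals
consist of integers, and the length $|I|$ of an interval is its number of
elements. We write $(k)_i=k(k-1)\cdots(k-i+1)$. The $p$-torsion of an abelian
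group $M$ is $M_{(p)}$, and its quotient by $p$-th powers is $M/(p)$.

\bigskip
\noindent{\bf\large Introduction :}

The Mirimanoff polynomials are $M_k(X)=\sum_{j=1}^{p-1}j^{k-1}X^j$. Put
$$\cS(t)=\{k\ \hbox{odd}\mid 3\leq k\leq p-2,\ M_k(t)\neq0\},\qquad
r_p(t)=\#\cS(t).$$
Karoubi and Lambre [10] used their Dennis trace with coefficients to prove that
a solution of $a^p=b^p+c^p$ in integers prime to $p$ forces
$$d_p^-\geq r_p(t)-2.$$
Here $d_p^-$ is the $p$-rank of the minus class group of $\Q(\zeta)$, and $t$ is
the ratio of two of these integers modulo $p$. They concluded that the first
case holds for $p$ if $r_p(t)\geq(p+11)/4$ for all
$t\in\Z/p\setminus\{0,\pm1\}$, a hypothesis which they checked for $p<1000$.

The classical lower bounds for the rank, due to Eichler [6] and Br\"uckner [2],
have order $\sqrt p$. Krasner's criterion [11] locates some of the indices
involved, in a range bounded by a power of $\log p$. Over $\Q$, Wiles [17] has
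settled Fermat's equation itself. Over other totally real fields there are
criteria for individual exponents ([9], [12]), and the modular method applies
when the solutions of an $S$-unit equation satisfy certain conditions [7].

Our first result bounds the size of $\cS(t)$ from below in every short interval,
without any hypothesis on $p$ or $t$.

\begin{theo}\label{short}
Let $N\leq p-1$ and let $J\subset[2,N]$ be an interval of length
$L\geq20\sqrt N$. Then
\begin{itemize}
\item[a)] $\displaystyle\#(\cS(t)\cap J)\geq
\min\left(\frac{L^2}{160N},\ \frac{L}{20N^{1/3}}\right)$;
\item[b)] $\displaystyle\#(\cS(t)\cap J)>\frac14N^{1/18}$.
\end{itemize}
\end{theo}

Let $F$ be a totally real number field. Call $x\in F$ {\sl $p$-admissible} if
the following two conditions hold.
\begin{itemize}
\item[(A1)] For every prime $\gq\nmid p$ of $F$ with $v_\gq(x)\geq0$, the
valuation $v_\gq(\Phi_p(x))$ is divisible by $p$.
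\item[(A2)] At some prime $\gp\mid p$ of $F$, the element $x$ is integral and
its residue $t$ is not $0$ or $\pm1$.
\end{itemize}
A solution of the first case over $F$ provides such an element (see 3.3).

Suppose that $p$ is unramified in $F$. Let $A$ be the ring of integers of
$F(\zeta)$, and let $\tau_a\in{\rm Gal}(F(\zeta)/F)$ send $\zeta$ to $\zeta^a$.
Denote by $C_k$ the subspace of $Cl(A)_{(p)}$ on which each $\tau_a$ acts as
$a^k$. The inequality of [10] then has the following stronger form.

\begin{theo}\label{class}
Suppose that $p$ is unramified in $F$ and that $F$ contains a $p$-admissible
element, with residue $t$. Then $C_k\neq0$ for all $k\in\cS(t)$. Hence, for every
$J$ as in Theorem \ref{short}, the number of odd $k\in J$ with $C_k\neq0$
satisfies the bounds a) and b). In particular, for large $p$,
$$\dim_{\Z/p}Cl(A)^-_{(p)}\geq r_p(t)\geq p^{2/3}/21.$$
\end{theo}

For $k$ near $p$, the condition $C_k\neq0$ makes $p$ divide the small rational
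number $\zeta_F(1-p+k)$. The size of these numbers allows an average of
$O_F(L^2\log p/p)$ such indices among the last $L$. Part a) falls short of this
average by a factor $\log p$. Part b) exceeds it by a power of $p$, which gives
an unconditional result.

\begin{theo}\label{almost}
Let $F$ be any totally real number field. The number of primes $p\leq X$ for
which $F$ contains a $p$-admissible element is $O_F(X^{17/18})$.
\end{theo}

\begin{cor}\label{fermat}
Let $F$ be any totally real number field. For all but $O_F(X^{17/18})$ primes
$p\leq X$, the equation $a^p=b^p+c^p$ has no solution in $F$ such that $a$, $b$,
$c$ are all units at some prime above $p$.
\end{cor}

We know of no earlier result giving the first case over an arbitrary totally
real field for a set of exponents of density one. Theorem \ref{almost} also has
content for $F=\Q$. It applies to $(a^p-b^p)/(a-b)=c^p$ with $a,b$ coprime and
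$p\nmid ab(a^2-b^2)$. This is part of the strong Fermat conjecture of Gras (see
[8]), which [17] does not cover.

We do not prove the inequality $r_p(t)\geq(p+11)/4$, nor that the exceptional set
in Corollary \ref{fermat} is finite. The second case is not treated.

The passage from $M_k(t)\neq0$ to $C_k\neq0$ is Kummer's argument, in the form
given in [10]. The averaging over $p$ is the one used for Bernoulli numbers in
[4]. The new step is Theorem \ref{short}. As in Stepanov's method [14], we compare
the degree of an auxiliary polynomial with its multiplicities at points of
$\Z/p$. The Wronskian argument at the start of the proof of Proposition
\ref{inj} is of a known kind ([1], [3]).

\section{Mirimanoff polynomials as moments.}

In 1.1 the values $M_k(t)$ are written as moments of a rational function
$\varphi$. In 1.2 we build one small space which contains many translates of
$\varphi$ and of its derivatives.

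\subsection{The moments $u_e$.}

Let $\cO\subset\kappa(T)$ be the ring of rational functions with no pole at
$T=1$. Let $T$ act on $\kappa[Y]$ by $R(Y)\mapsto R(Y+1)$. Since $(T-1)^p$ acts
as zero, this action extends to $\cO$. Put
$\langle\rho,R\rangle=(\rho R)(0)$ and $\theta=T\,d/dT$. Then
\begin{equation}\label{rules}
\langle T^h\rho,R(Y)\rangle=\langle\rho,R(Y+h)\rangle,\qquad
\langle\theta\rho,R\rangle=\langle\rho,YR\rangle.
\end{equation}
The second formula is clear for $\rho=T^h$. It follows in general because
$\cO=\kappa[T]+(T-1)^p\cO$ and $\theta$ preserves $(T-1)^p\cO$.

Let $H$ be another variable. For $\rho\in\cO$ and $k\geq0$, set
$$\rho[k]=\langle\rho,(Y+H)^k\rangle\in\kappa[H].$$
This polynomial has degree at most $k$. Say that $\rho$ is {\sl monic of order}
$i$ if $\rho\equiv(T-1)^i$ modulo $(T-1)^{i+1}$. In that case
$\langle\rho,Y^l\rangle$ is $0$ for $l<i$ and $i!$ for $l=i$, so
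\begin{equation}\label{lead}
\rho[k]=H^{k-i}\big((k)_i+O(H^{-1})\big).
\end{equation}

Now put $G=(1-tT)(1-T/t)$ and
$$\varphi=\frac1{1-tT}-\frac1{1-T/t}=\frac{(t-t^{-1})T}{G},\qquad
u_e=\langle\varphi,Y^e\rangle.$$
By (\ref{rules}),
\begin{equation}\label{local}
(T^h\theta^i\varphi)[k]=\sum_{e=0}^k\binom ke u_{e+i}\,(H+h)^{k-e}.
\end{equation}

\begin{lemma}\label{moments}
For $1\leq e\leq p-2$, we have $u_e\neq0$ if and only if $e+1\in\cS(t)$.
\end{lemma}

\begin{proof}
Summing two geometric series gives
\begin{equation}\label{geom}
\varphi\equiv\frac1{1-t^p}\sum_{j=0}^{p-1}(t^j+t^{p-j})T^j\pmod{T^p-1}.
\end{equation}
Hence $u_e=(1+(-1)^e)M_{e+1}(t)/(1-t^p)$ for $e\geq1$.
\end{proof}

\subsection{The space $W$.}

Let $m,n\geq1$ be integers with $w=m+2n\leq p$. Define
$$W=\{P/G^n\mid P\in\kappa[T],\ \deg P<w\}.$$

\begin{lemma}\label{space}
The space $W$ has a basis $\rho_0,\ldots,\rho_{w-1}$ with $\rho_i$ monic of
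order $i$. It contains the polynomials of degree $<m$. For each $h$ with
$0\leq h<m$, it contains the $n$ functions $T^h\theta^i\varphi$, $0\leq i<n$,
and these are linearly independent modulo $\kappa[T]$.
\end{lemma}

\begin{proof}
Take $\rho_i=G(1)^n(T-1)^i/G^n$. The second assertion holds because $\deg G=2$.
The function $\theta^i\varphi$ vanishes at infinity and its denominator divides
$G^{i+1}$, so $T^h\theta^i\varphi\in W$. Since $t\neq0,\pm1$, the function
$\varphi$ has a simple pole at $T=t$. As $i<p$, the pole of $\theta^i\varphi$
there has order exactly $i+1$. This proves the independence.
\end{proof}

\section{Non-vanishing in short intervals.}

Part a) of Theorem \ref{short} is proved in 2.1, using only indices at which the
moments vanish. For part b) we work in $W\otimes W$ and eliminate the non-zero
moments. This gives $n^2$ vanishing rows at each point, while the cost of the
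elimination is only linear in $n$. The result needed to show that the determinant
is non-zero is proved in 2.2, and the count is made in 2.3.

Fix $N$, $J$ and $L$ as in Theorem \ref{short}, and put
$\sigma=\#(\cS(t)\cap J)$. By Lemma \ref{moments}, the interval
$J'=J-1\subset[1,N-1]$ contains exactly $\sigma$ indices $e$ with $u_e\neq0$.

\subsection{A determinant with one index.}

\begin{prop}\label{linear}
Let $m,n\geq1$ and $w=m+2n$. Let $0\leq k_1<\cdots<k_w<p$, and suppose that
$u_e=0$ whenever $k_l\leq e<k_l+n$ for some $l$. Then
$$\frac{mn(n+1)}2\leq2nk_1+\sum_{l=1}^w(k_l-k_1-l+1).$$
\end{prop}

\begin{proof}
Consider $V(H)=\det(\rho_i[k_l])$. The Vandermonde determinant $\det((k_l)_i)$
is non-zero in $\kappa$. By (\ref{lead}), $V$ is therefore non-zero, of degree
$\sum k_l-w(w-1)/2$.

Let $0\leq h<m$. Up to a non-zero constant, $V$ can be computed in a basis of $W$
containing $T^h$ and the $T^h\theta^i\varphi$, $0\leq i<n$. The row of $T^h$ is
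divisible by $(H+h)^{k_1}$. By (\ref{local}), the row of $T^h\theta^i\varphi$ is
divisible by $(H+h)^{i+1}$. Hence $m(k_1+n(n+1)/2)\leq\deg V$, which is the
stated inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{short} a)]
Put $g=\max(20N/L,\frac52N^{1/3})$. Since $N\geq L\geq20\sqrt N$, we have
$N\geq400$ and $1<g\leq\sqrt N$. Take $n=\lceil g\rceil-1$ and
$m=\lfloor8N/g\rfloor$. Then $g\leq w\leq10N/g$.

Call $k\in J'$ free if $[k,k+n-1]\subset J'$ and $u_k=\cdots=u_{k+n-1}=0$. The
number $\beta$ of non-free elements of $J'$ is less than $n(\sigma+1)$. Apply
Proposition \ref{linear} to $w$ successive free elements. As $k_1\leq N-w$ and
$m(n+1)\geq8N-g$, it gives
$$\sum_l(k_l-k_1-l+1)\geq2nN.$$
The term of index $l$ counts the non-free elements between $k_1$ and $k_l$. Sum
over all groups of $w$ successive free elements. Each non-free element is counted
at most $w(w-1)/2$ times, so
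$$(L-\beta-w+1)\,2nN\leq\beta w^2/2.$$
This also holds if there is no such group. It follows that
$$L\leq\frac{10N}g+(\sigma+1)\Big(g+\frac{25N}{g^2}\Big)
\leq\frac L2+\frac{13}5(\sigma+1)g.$$
Since $L/g\geq20$, we obtain $\sigma\geq5L/(26g)-1\geq L/(8g)$, as required.
\end{proof}

\subsection{Functions of two indices.}

Let $I=[a,b]\subset[0,p-1]$, and let $\Delta_1$, $\Delta_2$ be the forward
differences in the two coordinates of $I^2$. Say that $f:I^2\to\kappa$ has
{\sl type} $w$ if $\Delta_1^w\Delta_2^wf$ vanishes wherever it is defined.

\begin{lemma}\label{support}
Let $f$ have type $w$.
\begin{itemize}
\item[a)] The product of $f$ and a polynomial of degree at most $D$ in each
variable has type $w+D$.
\item[b)] If $f$ vanishes outside $B_1\times B_2$, and $I\setminus B_1$ and
$I\setminus B_2$ each have at least $w$ elements, then $f=0$.
\end{itemize}
\end{lemma}

\begin{proof}
Part a) is the Leibniz rule for differences. For b), note that a function on $I$
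killed by $\Delta^w$ is a polynomial of degree $<w$, so it is zero if it has $w$
zeros. Apply this to $\Delta_2^wf$ in the first variable, and then to $f$ in the
second.
\end{proof}

For $e=(e_1,e_2)$, write $|e|=e_1+e_2$ and $y^e=y_1^{e_1}y_2^{e_2}$, and put
$z=y_1+y_2$. To $P=\sum P_ky^k\in\kappa[y_1,y_2]$ attach the function
$$P^\flat(k)=k_1!\,k_2!\,P_k\qquad(k\in I^2).$$

\begin{prop}\label{inj}
Let $M,\lambda,w\geq1$ and $D=M^2$. Let $\Sigma$ be a set of at most $M$ pairs of
non-negative integers, and let $E$ be the set of all their coordinates. Let $B$
be the set of elements of $I$ at distance at most $D$ from $E\cup\{a,b\}$. Assume
that
\begin{itemize}
\item[1)] any two elements of $E$ differ by less than $p/2$;
\item[2)] $E$ has no element in $[b-D+1,b]$;
\item[3)] $|I|\geq w+\lambda+3D$ and $|I\setminus B|\geq w$.
\end{itemize}
Let $P=\sum_{e\in\Sigma}y^e\gamma_e(z)$, where the $\gamma_e$ are polynomials of
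degree $<\lambda$. If $P^\flat$ has type $w$, then $P^\flat=0$.
\end{prop}

\begin{proof}
{\sl Step 1: reduction to independent terms.} Put $X=y_1/z$, so that
$y^e=z^{|e|}\mu_e$ with $\mu_e=X^{e_1}(1-X)^{e_2}$. Consider the operators
$${\cal D}_l=(y_1y_2)^l\Big(\frac\partial{\partial y_1}
-\frac\partial{\partial y_2}\Big)^l
=z^l\big(X(1-X)\big)^l\frac{\partial^l}{\partial X^l},$$
where the last derivative is taken at constant $z$. They commute with functions
of $z$. We have ${\cal D}_ly^e=Q_{l,e}\,y^e$, where $Q_{l,e}$ is a form of degree
$l$ in $y_1,y_2$. For a subset $\Gamma\subset\Sigma$ with $r$ elements, put
$$Q_\Gamma=\det(Q_{l,e})_{0\leq l<r,\ e\in\Gamma}.$$
This is a form of degree $r(r-1)/2\leq D/2$. Up to a non-zero factor, it is the
Wronskian of the $\mu_e$, $e\in\Gamma$.

If these $\mu_e$ are linearly independent over $\kappa$, then $Q_\Gamma\neq0$.
Indeed, by 1), removing a common factor turns them into polynomials of degree
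$<p$. Their span has a basis with distinct degrees, and the leading coefficient
of the Wronskian of a monic such basis is the Vandermonde determinant of these
degrees.

Suppose instead that the $\mu_e$, $e\in\Gamma$, form a minimal dependent family.
The Wronskians of the subfamilies indexed by $\Gamma\setminus\{e\}$ are then
non-zero and proportional. So the functions
$z^{|e|}y^{-e}Q_{\Gamma\setminus\{e\}}$, $e\in\Gamma$, are non-zero constant
multiples of one another. Comparing the powers of $z$ dividing them shows that
the numbers $|e|$, $e\in\Gamma$, differ by at most $D/2$.

Run through $\Sigma$ by increasing $|e|$, and discard $e$ if $\mu_e$ is a linear
combination of those already kept. Each discarded $y^e$ is then a combination of
terms $y^{e'}z^{|e|-|e'|}$, with $e'$ kept and $0\leq|e|-|e'|\leq D/2$. Thus
$$P=\sum_{e\in\Gamma}y^e\gamma_e(z),\qquad\deg\gamma_e<\lambda+D/2,$$
for new polynomials $\gamma_e$ and a subset $\Gamma$ with $Q=Q_\Gamma\neq0$. Let
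$r=\#\Gamma$ and $\delta=\deg Q\leq D/2$.

\smallskip
{\sl Step 2: isolating one term.} We have
${\cal D}_lP=\sum_eQ_{l,e}\,y^e\gamma_e(z)$. For each $e\in\Gamma$, Cramer's rule
gives
$$Q\,y^e\gamma_e(z)=\sum_{l<r}R_{l,e}\,{\cal D}_lP,$$
where $R_{l,e}$ is a form of degree $\delta-l$. The operator $R_{l,e}{\cal D}_l$
is a combination of operators $y^\alpha\partial^\beta$ with
$\beta_1\leq\alpha_1\leq D$, $\beta_2\leq\alpha_2\leq D$ and
$|\alpha|-|\beta|=\delta$. Put $I_1=[a+\delta,b]$. For $k\in I_1^2$ we have
$k-\alpha+\beta\in I^2$ and
$$(y^\alpha\partial^\beta P)^\flat(k)
=(k_1)_{\alpha_1}(k_2)_{\alpha_2}\,P^\flat(k-\alpha+\beta).$$
By Lemma \ref{support} a), the function $(Qy^e\gamma_e(z))^\flat$ has type $w+D$
on $I_1^2$. It is supported in a product of two intervals of length $\lambda+D$.
By 3) and Lemma \ref{support} b), it vanishes on $I_1^2$.

Taking homogeneous components, we conclude: if $z^j$ occurs in $\gamma_e$, then
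the coefficient of $y^{k'}$ in $Qy^ez^j$ is zero for every $k'\in I_1^2$.

\smallskip
{\sl Step 3: the support of $P^\flat$.} Suppose that $P^\flat(k)\neq0$ for some
$k\in I^2$ with $k_1\notin B$. Then there are $e\in\Gamma$ and a power $z^j$
occurring in $\gamma_e$ such that $k_1\geq e_1$, $k_2\geq e_2$ and $|k|=|e|+j$.

Put $c=\min(k_2+\delta,b-\delta)$. Consider the $\delta+1$ pairs $k'$ with
$$c\leq k'_2\leq c+\delta,\qquad|k'|=|k|+\delta.$$
By 2) we have $e_2\leq b-D$. Hence $k'_2\in I_1$ and $k'_2\geq e_2$. Also
$k_1-\delta\leq k'_1\leq k_1+2\delta$. Since $k_1\notin B$, this gives
$k'_1\in I_1$ and $k'_1\geq e_1$. By Step 2, at least $\delta+1$ of the
$j+\delta+1$ coefficients of the form $Qz^j$ vanish.

On the other hand, $j+\delta<\lambda+D<p$. A non-zero polynomial
$\sum c_iX^i$ of degree $<p$ divisible by $(1+X)^j$ has at least $j+1$ non-zero
coefficients. This is Haj\'os's lemma, and follows from the Vandermonde system
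$\sum_i(-1)^ic_i\,i^l=0$, $0\leq l<j$. So at most $\delta$ coefficients of $Qz^j$
vanish, a contradiction.

The same argument applies if $k_2\notin B$. Thus $P^\flat$ is supported in
$B\times B$, and it is zero by 3) and Lemma \ref{support} b).
\end{proof}

\subsection{A determinant with two indices.}

\begin{proof}[Proof of Theorem \ref{short} b)]
Suppose that $\sigma\leq N^{1/18}/4$. By part a), $\sigma\geq1$, so
$N\geq4^{18}$.

\smallskip
{\sl Step 1: parameters.} Put $q=\sqrt N$ and
$$m=\lfloor4q\rfloor+1,\quad n=16\sigma^2,\quad w=m+2n,\quad\lambda=m+n,\quad
M=2n\sigma^2,\quad D=M^2.$$
Then $n\leq D$ and $\sigma D=2^{10}\sigma^9\leq q/256$.

Let $e_0=\min J'$. Let $S$ be the set of $s$ with $e_0+n\leq s\leq e_0+15q$ and
$u_s\neq0$. It has at most $\sigma$ elements. Define
$$\Sigma=\{(s_1-n+1+i,\ s_2-n+1)\mid s_1,s_2\in S,\ 0\leq i\leq2n-2\}.$$
This set has at most $M$ elements. Its set of coordinates $E$ lies within
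distance $n-1$ of $S$, so two coordinates differ by at most $16q<p/2$.

Put $a=e_0+m+n$. At most $\sigma(2n+D)<q-1$ integers $b$ violate condition 2) of
Proposition \ref{inj}. Choose $b$ satisfying it, with $a+9q\leq b\leq a+10q$, and
let $I=[a,b]$. Then $b+n\leq e_0+15q<N$. Condition 3) holds because
$|I|\geq9q$, $w+\lambda+3D\leq8q+8D$ and $|B|\leq8\sigma D$. So Proposition
\ref{inj} applies.

Let $\cC$ be the $\kappa$-span of the functions $(y^ez^j)^\flat$ on $I^2$, for
$e\in\Sigma$ and $0\leq j<\lambda$. It contains no non-zero function of type $w$,
and
\begin{equation}\label{dim}
\dim\cC\leq M\lambda\leq4n\sigma^2m=n^2m/4.
\end{equation}

\smallskip
{\sl Step 2: a congruence.} Let $0\leq h<m$ and $0\leq i_1,i_2<n$. We claim that
the function
\begin{equation}\label{special}
k\longmapsto(T^h\theta^{i_1}\varphi)[k_1]\cdot(T^h\theta^{i_2}\varphi)[k_2]
\qquad(k\in I^2)
\end{equation}
is congruent modulo $(H+h)^m$ to an element of $\cC\otimes\kappa[H]$. By
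(\ref{local}), it is congruent to
$$\sum_{j<m}(H+h)^j\sum_{a-m<e_1,e_2\leq b}
\frac{u_{e_1+i_1}u_{e_2+i_2}}{e_1!\,e_2!\,j!}\,(y^ez^j)^\flat.$$
In a non-zero term, $s_1=e_1+i_1$ and $s_2=e_2+i_2$ belong to $S$, and
$$y^e=y_1^{s_1-n+1}y_2^{s_2-n+1}\cdot y_1^{n-1-i_1}(z-y_1)^{n-1-i_2}.$$
Expanding the last factor shows that $(y^ez^j)^\flat\in\cC$. This proves the
claim.

\smallskip
{\sl Step 3: the matrix.} Let $\Pi(Y)=Y(Y-1)\cdots(Y-m+1)$, so that
$\Pi(\theta)=T^m(d/dT)^m$. This operator kills the polynomials of degree $<m$.
For $0\leq i<2n$, the function $\psi_i=\Pi(\theta)\rho_{m+i}/(m+i)_m$ is monic of
order $i$. Hence the $\psi_i$ form a basis of $W'=\Pi(\theta)W$, and the kernel
of $\Pi(\theta)$ on $W$ is exactly the space of polynomials of degree $<m$. By
Lemma \ref{space}, for each $h$ with $0\leq h<m$, the $n$ elements
$\Pi(\theta)(T^h\theta^i\varphi)$ of $W'$ are independent.

Write $\Pi(Y)=\sum_{l=0}^m\pi_l(H)(Y+H)^l$. The leading term of $\pi_l$ is
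$\binom ml(-H)^{m-l}$. Put $I_0=[a,b-m]$. For $f:I^2\to\kappa[H]$, define
$$(\Lambda f)(k)=\sum_{0\leq l_1,l_2\leq m}\pi_{l_1}\pi_{l_2}\,f(k+l)
\qquad(k\in I_0^2).$$
The map $\Lambda$ is $\kappa[H]$-linear. By (\ref{rules}), it sends
$\rho[k_1]\rho'[k_2]$ to $(\Pi(\theta)\rho)[k_1]\,(\Pi(\theta)\rho')[k_2]$.

Choose a basis of $\cC$ among the functions $(y^ez^j)^\flat$. Form a matrix over
$\kappa[H]$, with columns indexed by $k\in I_0^2$, whose rows are
\begin{itemize}
\item the $4n^2$ functions $\psi_{i_1}[k_1]\,\psi_{i_2}[k_2]$, for
$0\leq i_1,i_2<2n$;
\item the functions $\Lambda f$, for $f$ in the chosen basis of $\cC$.
\end{itemize}

We show that these rows are independent over $\kappa(H)$. Each basis element $f$
is supported on a line $|k|=s$. This fact and (\ref{lead}) give
\begin{align*}
(\Lambda f)(k)&=H^{|k|+2m-s}\big(\Delta_1^m\Delta_2^mf(k)+O(H^{-1})\big),\\
\psi_{i_1}[k_1]\,\psi_{i_2}[k_2]
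&=H^{|k|-i_1-i_2}\big((k_1)_{i_1}(k_2)_{i_2}+O(H^{-1})\big).
\end{align*}
After scaling rows and columns by powers of $H$, it suffices to show that the
displayed constant terms are independent over $\kappa$. A relation among them has
the form $\Delta_1^m\Delta_2^mf=R$ on $I_0^2$, where $f\in\cC$ and $R$ is a
polynomial of degree $<2n$ in each variable. Then $f$ has type $m+2n=w$, so
$f=0$. As $|I_0|\geq2n$, the polynomial $R$ is zero as well.

The matrix therefore has a non-zero maximal minor $V(H)$. The rows of the first
kind have degree at most $2N$, and those of the second kind at most $2m$. By
(\ref{dim}),
\begin{equation}\label{degree}
\deg V\leq8n^2N+n^2m^2/2.
\end{equation}

\smallskip
{\sl Step 4: the zeros of $V$.} Fix $h$ with $0\leq h<m$. Replace the $\psi_i$ by
a basis of $W'$ containing the $\Pi(\theta)(T^h\theta^i\varphi)$, $0\leq i<n$.
This multiplies $V$ by a non-zero constant. Now $n^2$ of the rows are the images
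under $\Lambda$ of the functions (\ref{special}). By Step 2, we can make each of
them divisible by $(H+h)^m$ by subtracting a $\kappa[H]$-combination of rows of
the second kind. So $(H+h)^{n^2m}$ divides $V$.

The $m$ values of $h$ are distinct in $\kappa$, whence $\deg V\geq n^2m^2$.
Together with (\ref{degree}), this gives $m^2\leq16N$. But $m>4\sqrt N$, a
contradiction.
\end{proof}

\section{Applications to Fermat's equation.}

Theorem \ref{class} is proved in 3.1. In 3.2 we recall the link between the
spaces $C_k$ and zeta values, and in 3.3 we average over $p$. The field $F$ is
totally real of degree $d$, and in 3.1 and 3.2 the prime $p$ is unramified in
$F$. Then $F(\zeta)/F$ has degree $p-1$ and is totally ramified at every prime
above $p$.

\subsection{An element of $K_1(A;\Z/p)$ and its trace.}

Let $\cU\subset F(\zeta)^\times/(p)$ consist of the classes of elements whose
valuations are all divisible by $p$. It is identified with $K_1(A;\Z/p)$ in [10].
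Taking the $p$-th root of a principal ideal gives the exact sequence of Galois
modules
\begin{equation}\label{exact}
1\longrightarrow A^\times/(p)\longrightarrow\cU\longrightarrow Cl(A)_{(p)}
\longrightarrow1.
\end{equation}

\begin{proof}[Proof of Theorem \ref{class}]
Let $x$ be $p$-admissible, and put
$$\alpha=\frac{1-x\zeta}{1-x\zeta^{-1}}.$$
We first check that $\alpha$ defines an element of $\cU$. Let $\mathfrak Q$ be a
prime of $A$. If $\mathfrak Q\mid p$, then $\mathfrak Q$ is fixed by $\tau_{-1}$,
so $v_{\mathfrak Q}(\alpha)=0$. If $v_{\mathfrak Q}(x)<0$, then again
$v_{\mathfrak Q}(\alpha)=0$. In the remaining case, at most one factor of
$\Phi_p(x)=\prod_{i=1}^{p-1}(1-x\zeta^i)$ is a non-unit at $\mathfrak Q$. Its
valuation is divisible by $p$, by (A1).

Let $\gp$ be as in (A2), with residue field $\kappa$, and let $\mathfrak P$ be
the prime of $A$ above it. The polynomial $\Phi_p(T+1)$ is Eisenstein at $\gp$.
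Hence
$$A/\gp A\cong\kappa[T]/(T-1)^{p-1}\cong\kappa[y]/(y^{p-1}),$$
where $\zeta$ maps to $T$, and $T$ to the truncated exponential of $y$. The
automorphism $\tau_a$ acts by $y\mapsto ay$. For a unit $v$ of this ring, define
Kummer's logarithmic derivatives by
$$\frac{v'}v\equiv\sum_{k=1}^{p-2}\ell_k(v)\frac{y^{k-1}}{(k-1)!}
\pmod{y^{p-2}}.$$
Every class in $\cU$ is represented by a unit at $\mathfrak P$, unique up to the
$p$-th power of such a unit. We thus obtain homomorphisms
$\ell_k:\cU\to\kappa$ with $\ell_k\circ\tau_a=a^k\ell_k$. They are the
coordinates at $\mathfrak P$ of the Dennis trace of [10], 2.5.

Differentiation gives $\alpha'/\alpha=1-\varphi(T)$. By (\ref{geom}), the
coefficient of $y^e/e!$ in $\varphi(T)$ is $u_e$. So for $k\in\cS(t)$ we have
$\ell_k(\alpha)=-u_{k-1}\neq0$. The component of $\alpha$ in the eigenspace of
index $k$ of $\cU$ is therefore non-trivial.

The eigenspace of index $k$ of $A^\times/(p)$ is trivial. Indeed, let the class
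of a unit $\varepsilon$ lie in it. Since $k$ is odd, $\varepsilon^2$ has the same
class as $\varepsilon/\tau_{-1}(\varepsilon)$. This is a root of unity, because
$F(\zeta)$ is a CM field, so its class lies in the eigenspace of index $1$. As
$3\leq k\leq p-2$, the class of $\varepsilon$ is trivial.

By (\ref{exact}), $C_k\neq0$. The remaining assertions follow from Theorem
\ref{short}, the last one with $J=[2,p-1]$.
\end{proof}

\subsection{Values of the Dedekind zeta function.}

Let $\omega$ be the Teichm\"uller character of ${\rm Gal}(F(\zeta)/F)$. We use
three known results.
\begin{itemize}
\item[(Z1)] For every even $j\geq2$ and every integer $c\geq2$, the number
$(c^{dj}-1)\zeta_F(1-j)$ lies in $\Z[1/c]$ (Deligne and Ribet [5]).
\item[(Z2)] Let $k$ be odd, $3\leq k\leq p-2$, and let $j=p-k$. Then
$L_F(0,\omega^{-k})$ and $\zeta_F(1-j)$ lie in $\Z_p$ and are congruent modulo
$p$ ([5]).
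\item[(Z3)] For the same $k$, the $\omega^k$-part of the Sylow $p$-subgroup of
$Cl(A)$ has the same order as $\Z_p/L_F(0,\omega^{-k})\Z_p$ (Wiles [16],
Theorem 3).
\end{itemize}
In (Z2), up to Euler factors congruent to $1$, the two numbers are values of the
$p$-adic $L$-function of $\omega^j$. This character is non-trivial and has order
prime to $p$, so the function is given by a power series over $\Z_p$. The theorem
quoted in (Z3) applies because $\omega^k$ is odd, differs from $\omega$, has
order prime to $p$, and is ramified at every prime above $p$. For $F=\Q$, what we
need of (Z2) and (Z3) is Herbrand's theorem ([15], 6.3).

\begin{lemma}\label{zeta}
For even $j\geq2$, the number $b_j=(2^{dj}-1)(3^{dj}-1)\zeta_F(1-j)$ is a
non-zero integer, and $\log|b_j|=O_F(j\log j)$. If $k$ is odd, $3\leq k\leq p-2$
and $C_k\neq0$, then $p$ divides $b_{p-k}$.
\end{lemma}

\begin{proof}
By (Z1), $b_j\in\Z[1/2]\cap\Z[1/3]=\Z$. If $\delta_F$ is the discriminant of $F$,
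the functional equation gives
$$|\zeta_F(1-j)|=\delta_F^{\,j-1/2}
\Big(\frac{2\,(j-1)!}{(2\pi)^j}\Big)^d\zeta_F(j).$$
This proves the non-vanishing and the estimate. The last assertion follows from
(Z2) and (Z3).
\end{proof}

\subsection{The first case for almost all exponents.}

\begin{proof}[Proof of Theorem \ref{almost}]
Let $X$ be large in terms of $F$. Let $\cal E$ be the set of primes $p$ with
$X/2<p\leq X$ for which $F$ contains a $p$-admissible element. These primes are
unramified in $F$. Consider the non-zero integer
$$\Omega=\prod_{\substack{2\leq j\leq21\sqrt X\\ j\ {\rm even}}}b_j.$$
By Lemma \ref{zeta}, $\log|\Omega|=O_F(X\log X)$.

For $p\in\cal E$, apply Theorem \ref{class} with $N=p-1$ and
$J=[p-\lceil20\sqrt p\,\rceil,\ p-1]$. More than $(p-1)^{1/18}/4$ odd indices
$k\in J$ have $C_k\neq0$. For each of them, $p$ divides the factor $b_{p-k}$ of
$\Omega$. Hence $v_p(\Omega)\geq X^{1/18}/5$, and
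$$\#{\cal E}\cdot\frac{X^{1/18}}5\log\frac X2\leq\log|\Omega|=O_F(X\log X).$$
So $\#{\cal E}=O_F(X^{17/18})$. Summing over dyadic intervals finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{fermat}]
Let $p\geq5$ and $a^p=b^p+c^p$, where $a,b,c\in F$ are units at $\gp\mid p$. For
$x=b/a$ we have
$$(1-x)\Phi_p(x)=(c/a)^p.$$
Let $\gq\nmid p$ with $v_\gq(x)\geq0$. Since $\Phi_p(1)=p$, one of the two
factors on the left is a unit at $\gq$. So $b/a$ satisfies (A1), and by symmetry
so does $c/a$.

The residues of $b/a$ and $c/a$ at $\gp$ are non-zero and have sum $1$. Hence
neither equals $1$. They are not both $-1$, since $p\neq3$. Thus one of $b/a$ and
$c/a$ is $p$-admissible, and Theorem \ref{almost} applies.
\end{proof}

\noindent{\sc Remark.} Kummer's congruences are $B_{p-k}M_k(t)=0$ for odd $k$
with $3\leq k\leq p-2$, where the Bernoulli numbers $B_j$ are reduced modulo $p$
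([13], VII). A solution $t\neq0,\pm1$ makes $p$ divide $B_{p-k}$ for all
$k\in\cS(t)$. The proof of Theorem \ref{almost}, with $F=\Q$, therefore shows
that only $O(X^{17/18})$ primes $p\leq X$ admit such a solution, even in an
algebraic closure of $\Z/p$.

\bigskip
\noindent{\bf Bibliography}
\bigskip

\noindent[1] Brownawell W. D. \& Masser D. W., Vanishing sums in function fields,
{\sl Math. Proc. Cambridge Philos. Soc.}, {\bf 100}, 1986, pp. 427--434.
\medskip

\noindent[2] Br\"uckner H., Zum ersten Fall der Fermatschen Vermutung,
{\sl J. Reine Angew. Math.}, {\bf 274/275}, 1975, pp. 21--26.
\medskip

\noindent[3] Chattopadhyay A., Grenet B., Koiran P., Portier N. \& Strozecki Y.,
Factoring bivariate lacunary polynomials without heights, {\sl Proc. ISSAC}, 2013.
\medskip

\noindent[4] Chen E. et al., Almost all primes are partially regular,
arXiv:2602.05090.
\medskip

\noindent[5] Deligne P. \& Ribet K., Values of abelian $L$-functions at negative
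integers over totally real fields, {\sl Invent. Math.}, {\bf 59}, 1980,
pp. 227--286.
\medskip

\noindent[6] Eichler M., Eine Bemerkung zur Fermatschen Vermutung,
{\sl Acta Arith.}, {\bf 11}, 1965, pp. 129--131.
\medskip

\noindent[7] Freitas N. \& Siksek S., The asymptotic Fermat's Last Theorem for
five-sixths of real quadratic fields, {\sl Compos. Math.}, {\bf 151}, 2015,
pp. 1395--1415.
\medskip

\noindent[8] Gras G. \& Qu\^eme R., Some works of Furtw\"angler and Vandiver
revisited and Fermat's last theorem, arXiv:1103.4692.
\medskip

\noindent[9] Hao F. H. \& Parry C. J., The Fermat equation over quadratic fields,
{\sl J. Number Theory}, {\bf 19}, 1984, pp. 115--130.
\medskip

\noindent[10] Karoubi M. \& Lambre T., Quelques classes caract\'eristiques en
th\'eorie des nombres, arXiv preprint, June 2000.
\medskip

\noindent[11] Krasner M., Sur le premier cas du th\'eor\`eme de Fermat,
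{\sl C. R. Acad. Sci. Paris}, {\bf 199}, 1934, pp. 256--258.
\medskip

\noindent[12] Kraus A., Remarques sur le premier cas du th\'eor\`eme de Fermat
sur les corps de nombres, arXiv:1410.0546.
\medskip

\noindent[13] Ribenboim P., {\sl 13 Lectures on Fermat's Last Theorem}, Springer,
New York, 1979.
\medskip

\noindent[14] Stepanov S. A., On the number of points of a hyperelliptic curve
over a finite prime field, {\sl Izv. Akad. Nauk SSSR Ser. Mat.}, {\bf 33}, 1969,
pp. 1171--1181.
\medskip

\noindent[15] Washington L., {\sl Introduction to Cyclotomic Fields}, GTM 83,
Springer, New York, 1982.
\medskip

\noindent[16] Wiles A., The Iwasawa conjecture for totally real fields,
{\sl Ann. of Math.}, {\bf 131}, 1990, pp. 493--540.
\medskip

\noindent[17] Wiles A., Modular elliptic curves and Fermat's Last Theorem,
{\sl Ann. of Math.}, {\bf 141}, 1995, pp. 443--551.

\end{document}
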